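\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\Inc}{\mathscr I}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Points of increase and positivity of local time for fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Brownian path has no point of increase (Dvoretzky, Erd\H{o}s and Kakutani), and its local time is strictly positive at all levels between its minimum and its maximum (Ray). We prove that each of these theorems holds for fractional Brownian motion $B$ with Hurst parameter $H$ if and only if $H\le 1/2$. For $H>1/2$ the points of increase have Hausdorff dimension $1-\theta$ a.s., where $\theta\in(1-H,2-2H)$ is determined by $\PP(\sgn(h)B(h)\ge-1,\ |h|\le T)=T^{-\theta+o(1)}$. For every $H$ we show that a.s.\ each level set contains only a bounded number of points outside the support of its local time. Consequently, in any compact interval, every level set is either finite or of dimension $1-H$.
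\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{sec:intro}

Many path properties of Brownian motion extend to Gaussian processes with dependent increments after a change of exponents; see, e.g., \cite{Berman73,GH80,MP87,Xiao97}. This paper treats two classical properties whose fate depends on the sign of the correlations: the absence of points of increase, and the strict positivity of local time.

Let $B=\{B(t):t\in\R\}$ be a fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$, that is, a continuous centered Gaussian process with $B(0)=0$ and $\EE(B(t)-B(s))^2=|t-s|^{2H}$. For $\rho>0$ consider the two reflected processes
\[
Q^-_\rho(t)=\sup_{t-\rho\le s\le t}(B(s)-B(t)),\qquad
Q^+_\rho(t)=\sup_{t\le s\le t+\rho}(B(t)-B(s)).
\]
A time $t$ is a \emph{point of increase} if $Q^-_\rho(t)=Q^+_\rho(t)=0$ for some $\rho>0$. We write $\Inc$ for the set of such times.

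Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK61} proved that $\Inc$ is a.s.\ empty for $H=1/2$; shorter proofs are in \cite{Adelman85,Burdzy90,Peres96}. For L\'evy processes the question was settled in \cite{Bertoin94,Doney96,Fourati98}. All of these works use independence of increments. For fBm it is known that $\Inc$ has Lebesgue measure zero \cite{Berman83} and that the set of record times has dimension $H$ \cite{BCSW18}. To our knowledge, whether $\Inc$ is empty has not been decided for any $H\ne1/2$.

Our first result answers this question. Let $\dim$ denote Hausdorff dimension, and put
\begin{equation}\label{eq:theta}
p(T)=\PP\big(\sgn(h)B(h)\ge-1\text{ for all }|h|\le T\big),\qquad
\theta=\liminf_{T\to\infty}\frac{-\log p(T)}{\log T}.
\end{equation}

\begin{theorem}\label{thm:inc}
If $H\le1/2$, then $\Inc=\emptyset$ a.s. If $H>1/2$, then the lower limit in \eqref{eq:theta} is a limit, $1-H<\theta<2-2H$, and a.s., for every nonempty open interval $I$,
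\[
\dim(\Inc\cap I)=1-\theta,\qquad \dim B(\Inc\cap I)=\frac{1-\theta}{H}.
\]
\end{theorem}

Thus $2H-1<\dim\Inc<H$ for $H>1/2$. The value $2H-1$ is what one would predict by treating the zeros of $Q^-_\rho$ and $Q^+_\rho$ as independent sets of dimension $H$, so that prediction is wrong. We do not determine the exact value of $\theta$.

Now let $L(x,J)$ be the jointly continuous local time of $B$ at level $x$ in the time set $J$. For Brownian motion, Ray's description of local times \cite{Ray63} shows that $L(x,[0,1])>0$ at all levels strictly between the minimum and the maximum. For fBm, Monrad and Pitt \cite{MP87} proved that level sets have dimension $1-H$ simultaneously at all levels where the local time is positive. We know of no description of that random set of levels for $H\neq1/2$. For a compact interval $J$, let
\[
\mathscr Z(J)=\Big\{x:\ \min_JB<x<\max_JB,\ L(x,J)=0\Big\}.
\]
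Our second result shows that Ray's theorem has the same threshold.

\begin{theorem}\label{thm:ray}
If $H\le1/2$, then a.s.\ $\mathscr Z(J)=\emptyset$ for all compact intervals $J$. If $H>1/2$, then $\mathscr Z([0,1])$ is nonempty with positive probability, and
\[
\operatorname*{ess\,sup}\dim\mathscr Z([0,1])=\frac{1-\theta}{H}\in\Big(2-\frac1H,\,1\Big).
\]
\end{theorem}

The two theorems are connected by the following result, which holds for all $H$. Let $\mathscr L_m$ be the set of levels $x$ for which $B^{-1}(x)\setminus\supp L(x,\cdot)$ has at least $m$ points.

\begin{theorem}\label{thm:level}
For every $H\in(0,1)$ there is $c_*>0$ such that, a.s., $\dim\mathscr L_m\le1-c_*m$ for $1\le m\le1/c_*$, and $\mathscr L_m=\emptyset$ for $m>1/c_*$.
\end{theorem}

\begin{corollary}\label{cor}
Almost surely, for all $x\in\R$ and all compact intervals $J$, the set $B^{-1}(x)\cap J$ is finite if $L(x,J)=0$ and has dimension $1-H$ otherwise. If $H\le1/2$, it has dimension $1-H$ whenever $\min_JB<x<\max_JB$.
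\end{corollary}

The proofs loosely resemble the scheme by which D\polhk{e}bicki and Kosi\'nski \cite{DK17}, following Shao \cite{Shao92}, obtained an Erd\H{o}s--R\'ev\'esz law for reflected fBm. They express the reflected process through normalized increments of $B$ and cut time into blocks separated by short gaps. Normal comparison then shows that a long run of blocks without a crossing is exponentially unlikely, and Borel--Cantelli arguments finish the proof. We work with \emph{scales} around a fixed time. The additive error in Berman's inequality, which they use, is unsuited to our polynomially small probabilities. We use Slepian's inequality and an exactly independent decomposition.

Some ideas are borrowed. Peres \cite{Peres96} counts points of increase by means of one-sided persistence probabilities. Talagrand \cite{Talagrand95} searches through many scales for one at which a Gaussian path behaves well. A dimension formula in terms of a boundary crossing exponent was recently proved for the slow points of fBm by Khoshnevisan and Lee \cite{KL26}.

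Section~\ref{sec:prelim} recalls known facts about fBm and decomposes it into scales. Section~\ref{sec:aux} contains the lemmas, including the construction of points of increase. The main results are proved in Section~\ref{sec:proofs}.

\section{Properties of fractional Brownian motion}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line. They never depend on the parameter that tends to a limit.

\subsection{Asymptotics and local time}
Molchan \cite{Molchan99} proved that, as $T\to\infty$,
\begin{equation}\label{eq:molchan}
p_+(T):=\PP\big(B(h)\ge-1\text{ for all }0\le h\le T\big)=T^{-(1-H)+o(1)}.
\end{equation}
See \cite{Monch26} for sharper asymptotics in the rough case, which we do not need.

Let $\F_a=\sigma(B(u):u\le a)$. For $0\le a<s$, the conditional law of $B(s)$ given $\F_a$ is normal, with
\begin{equation}\label{eq:lnd}
\operatorname{Var}(B(s)\mid\F_a)=v_H(s-a)^{2H},\qquad v_H>0.
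\end{equation}
The form of \eqref{eq:lnd} follows from scaling and stationarity of increments. Positivity of $v_H$ follows from the moving average representation \cite{MVN68}.

The paths of $B$ are locally H\"older continuous of every order less than $H$. The local time has the following properties a.s.; see \cite{Berman73,GH80,Xiao97}.
\begin{enumerate}
\item[(L1)] For each compact interval $J$, $L(\cdot,J)$ is the density of the occupation measure of $B$ on $J$, and $L(x,[a,b])$ is continuous in $(x,a,b)$. Hence, for every $x$, $L(x,\cdot)$ is a nonatomic measure carried by $B^{-1}(x)$.
\item[(L2)] For some $\kappa=\kappa(H)\in(0,1)$ and each compact interval $J$ with rational endpoints, $L(\cdot,J)$ is H\"older continuous of order $\kappa$ on $\R$.
\item[(L3)] For all $\eta,T>0$, the ratio $L(x,J)/|J|^{1-H-\eta}$ is bounded over $x\in\R$ and intervals $J\subset[-T,T]$.
\end{enumerate}

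\subsection{Decomposition into scales}\label{sec:dec}
We use a standard continuous wavelet representation. Fix a nonzero smooth function $\phi$ with compact support in $(-1,1)$. We require $\phi\ge0$ if $H>1/2$, and $\int\phi=0$ if $H\le1/2$. For $(u,r)\in\R\times(0,\infty)$ put
\[
k_{s,t}(u,r)=r^{H-2}\int_s^t\phi\Big(\frac{v-u}{r}\Big)dv .
\]
Then $\|k_{s,t}\|_2^2=\int_0^\infty r^{2H-1}g(|t-s|/r)\,dr$, where $g(x)=\int\big(\int_v^{v+x}\phi\big)^2dv$. We have $g(x)\le C\min(x^2,x)$ if $H>1/2$, and $g(x)\le C\min(x^2,1)$ if $H\le1/2$. So the integral converges and is a constant multiple of $|t-s|^{2H}$. After normalizing $\phi$, we may therefore take $B(t)=W(k_{0,t})$, where $W$ is white noise on $\R\times(0,\infty)$.

For $t\in\R$ and $l\in\Z$ define
\[
D_l(t)=\{(u,r):2^{l-1}<\max(|u-t|,r)\le2^l\},\qquad
Y^t_l(h)=W(1_{D_l(t)}k_{t,t+h}),
\]
always taking continuous versions. For fixed $t$, the processes $h\mapsto2^{-lH}Y_l^t(2^lh)$, $l\in\Z$, are independent copies of $Y:=Y_0^0$.

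The process $Y$ vanishes at $0$ and is constant on $[2,\infty)$ and on $(-\infty,-2]$. It is smooth on $[-1/4,1/4]$, because only points of $D_0(0)$ with $r>1/4$ contribute there. Put
\[
\psi_l(h)=2^{lH}\min(2^{-l}|h|,1),\qquad
\xi_l(t)=\sup_{h\ne0}\frac{|Y^t_l(h)|}{\psi_l(h)}.
\]
For fixed $t$, the $\xi_l(t)$ are i.i.d.\ copies of an a.s.\ finite variable $\xi$. By Fernique's theorem, $\xi$ has all exponential moments. With $\gamma=\min(H,1-H)$, let
\[
\Xi_j(t)=\sum_{l\in\Z}2^{-\gamma|l-j|}\xi_l(t).
\]
For fixed $t$, a.s., we have $B(t+h)-B(t)=\sum_lY_l^t(h)$ for all $h$. The definition of $\psi_l$ gives
\begin{equation}\label{eq:inout}
\sum_{l\le j}|Y_l^t(h)|\le2^{jH}\sum_{l\le j}2^{-\gamma|l-j|}\xi_l(t),\qquad
\sum_{l>j}|Y_l^t(h)|\le2^{j(H-1)}|h|\sum_{l>j}2^{-\gamma|l-j|}\xi_l(t).
\end{equation}
In particular,
\begin{equation}\label{eq:osc}
\sup_{|h|\le2^j}|B(t+h)-B(t)|\le2^{jH}\,\Xi_j(t).
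\end{equation}
When $t=0$ we omit it from the notation.

Suppose now that $H>1/2$. Let $e_l$ be $2^{-l}$ times the indicator of $[-2^l,2^l]\times(2^{l-1},2^l]$. These functions are orthonormal, and $e_l$ vanishes outside $D_l(0)$. Put $f_l(h)=\langle k_{0,h},e_l\rangle$, so that $f_l(h)=2^{lH}f_0(2^{-l}h)$. The derivative $f_0'$ is continuous, nonnegative, compactly supported and positive at $0$. Therefore
\begin{equation}\label{eq:f}
c\,\psi_l(h)\le\sgn(h)f_l(h)\le C\psi_l(h).
\end{equation}
Replacing $W$ by $W+\lambda e_0$ adds $\lambda f_0$ to $Y$, and by the Cameron--Martin theorem it preserves null sets. Choose $K_0$ with $\PP(\xi\le K_0)>0$, and then $\lambda$ large. We obtain, for $H>1/2$ and every $K>0$,
\begin{equation}\label{eq:lift}
\PP\big(\sgn(h)Y(h)\ge K\psi_0(h)\text{ for all }h\big)>0.
\end{equation}

\section{Auxiliary Lemmas}\label{sec:aux}

We use normal comparison in the following form \cite{Slepian62}.

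\begin{lem}[Slepian's inequality]\label{lem:slepian}
Let $U,V$ be continuous centered Gaussian processes indexed by a finite disjoint union of compact intervals. Suppose that they have equal variances and that $\EE U(s)U(t)\ge\EE V(s)V(t)$ for all $s,t$. Then $\PP(U\ge f)\ge\PP(V\ge f)$ for every continuous function $f$.
\end{lem}

The next lemma says that it is exponentially unlikely for many scales to be irregular.

\begin{lem}\label{lem:scales}
For every $A>0$ there is $K=K(A,H)$ such that, for every $t$ and every finite nonempty $S\subset\Z$,
\[
\PP\big(\#\{j\in S:\Xi_j(t)>K\}\ge|S|/8\big)\le e^{-A|S|}.
\]
\end{lem}

\begin{proof}
Let $w=\sum_{i\in\Z}2^{-\gamma|i|}$. We can write $\sum_{j\in S}\Xi_j(t)=\sum_lw_l\xi_l(t)$, where $0\le w_l\le w$ and $\sum_lw_l=w|S|$. By independence and Jensen's inequality,
\[
\EE\exp\Big(\sum_{j\in S}\Xi_j(t)\Big)\le\prod_l(\EE e^{w\xi})^{w_l/w}=(\EE e^{w\xi})^{|S|}.
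\]
Markov's inequality gives the claim with $K=8(A+\log\EE e^{w\xi})$.
\end{proof}

\begin{lem}\label{lem:exponent}
If $H<1/2$, then $\theta\ge2-2H$. If $H>1/2$, then $\theta<2-2H$.
\end{lem}

\begin{proof}
The two halves $\{B(h)\}_{h\ge0}$ and $\{-B(-h)\}_{h\ge0}$ of the process $\sgn(h)B(h)$ are fBms. Their cross covariance is
\[
\Gamma(h,h')=\tfrac12\big((h+h')^{2H}-h^{2H}-h'^{2H}\big).
\]
If $H<1/2$, then $\Gamma\le0$. Lemma~\ref{lem:slepian} gives $p(T)\le p_+(T)^2$, and \eqref{eq:molchan} proves the first claim.

Let $H>1/2$ and $T=2^N$. For $0<h\le h'$,
\[
\Gamma(h,h')=H(2H-1)\int_0^h\!\!\int_0^{h'}(v+v')^{2H-2}dv'dv\ge c\,h\,h'^{2H-1}.
\]
On the other hand, by \eqref{eq:f},
\[
\sum_lf_l(h)f_l(h')\le Ch\sum_l2^{l(2H-1)}\min(2^{-l}h',1)\le C\,h\,h'^{2H-1}.
\]
Let $\zeta=(\zeta_1,\dots,\zeta_N)$ be standard normal and put $Z=\nu\sum_{l=1}^N\zeta_lf_l$. By the last two displays we can fix $\nu\in(0,1]$, independent of $N$, so that $\EE Z(h)Z(h')\le\Gamma(h,h')$ for $h,h'\ge0$.

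The process $B-\sum_{l=1}^NW(e_l)f_l$ is independent of $W(e_1),\dots,W(e_N)$. Hence $B$ has the law of $V+Z$, for a continuous centered Gaussian process $V$ independent of $\zeta$. Let $V'$ be a further independent copy of $V$. Comparing the two halves with the pair $(V+Z,V'+Z)$ by Lemma~\ref{lem:slepian}, we get
\[
p(T)\ge\EE G(\zeta)^2,\qquad G(z):=\PP\Big(V+\nu\sum_{l=1}^Nz_lf_l\ge-1\text{ on }[0,T]\Big).
\]
For $a\ge0$ put
\[
m_a=\EE G(\zeta_1+a,\dots,\zeta_N+a)=\PP\Big(B+a\nu\sum_{l=1}^Nf_l\ge-1\text{ on }[0,T]\Big).
\]
A Gaussian change of measure and the Cauchy--Schwarz inequality give $m_a^2\le e^{a^2N}\EE G(\zeta)^2$. Thus $p(T)\ge e^{-a^2N}m_a^2$.

The covariance of $B$ is nonnegative on $[0,\infty)$. Apply Lemma~\ref{lem:slepian} to the intervals $[0,1]$ and $[2^{l-1},2^l]$, $1\le l\le N$. Together with \eqref{eq:f} and scaling, it yields
\[
m_a\ge p_+(1)\,\PP\big(B\ge-ca\text{ on }[1/2,1]\big)^N.
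\]
So there is $a_0$, independent of $N$, with $m_{a_0}\ge p_+(1)T^{-(1-H)/2}$. Gaussian measures are log-concave \cite{Borell74}, so $a\mapsto m_a$ is log-concave. Since $m_0=p_+(T)$, for $0<a<a_0$ we have
\[
m_a\ge m_0^{1-a/a_0}m_{a_0}^{a/a_0}\ge T^{-(1-H)(1-a/(2a_0))+o(1)}.
\]
Therefore $\theta\le2-2H-(1-H)a/a_0+a^2/\log2$. This is less than $2-2H$ for small $a$.
\end{proof}

We next replace the event in \eqref{eq:theta} by an event that depends on one block of scales only. The lower bound in the new event telescopes when consecutive blocks are added.

\begin{lem}\label{lem:block}
Let $H>1/2$ and $\theta<\beta<1$. There are an integer $q\ge2$ and a constant $K$, with $\PP(\Xi_0\le K)\ge1/2$, such that
\[
\pi:=\PP\Big(\sgn(h)\sum_{-q<l\le0}Y_l(h)\ge(K+1)\psi_0(h)-K\psi_{-q}(h)\text{ for all }h\Big)\ge2^{-q\beta}.
\]
\end{lem}

\begin{proof}
Fix $\eta\in(0,1/4)$ with $\theta+2\eta<(1-2\eta)\beta$. Since $p$ is monotone, there are arbitrarily large integers $N$ with $p(2^N)\ge2^{-N(\theta+\eta)}$. Consider only such $N$. Let $A_N$ be the event that defines $p(2^N)$, and put
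\[
S_1=\Z\cap[0,\eta N),\qquad S_2=\Z\cap(N-\eta N,N].
\]
Let $K_1$ be the constant of Lemma~\ref{lem:scales} for $A=2/\eta$. Taking $|S|=1$ in that lemma shows that $\PP(\Xi_0\le K_1)\ge1/2$.

For $i=1,2$, the probability that $\Xi_j>K_1$ for all $j\in S_i$ is at most $e^{-2N}$. This is at most $p(2^N)/4$ for large $N$. Hence there are deterministic $a\in S_1$ and $b\in S_2$ with
\[
\PP(A_N,\ \Xi_a\le K_1,\ \Xi_b\le K_1)\ge\frac{p(2^N)}{2N^2}.
\]
On this event, \eqref{eq:inout} gives the following bounds for $X(h)=\sgn(h)\sum_{a<l\le b}Y_l(h)$:
\[
X(h)\ge
\begin{cases}
-K_1\psi_a(h),&|h|\le2^a,\\
-1-K_1\psi_a(h)-K_1\psi_b(h),&2^a\le|h|\le2^b,\\
-K_1\psi_b(h),&|h|\ge2^b.
\end{cases}
\]
In the middle range we subtracted the terms with $l\le a$ and $l>b$ from $\sgn(h)B(h)\ge-1$. In that range $\psi_a(h)\ge1$. Put $K=K_1+1$ and note that $\psi_b\le2\psi_{b+1}$. It follows that
\[
\PP\big(X\ge-K\psi_a-2K\psi_{b+1}\text{ on }\R\big)\ge\frac{p(2^N)}{2N^2}.
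\]
The process $Y_{b+1}$ is independent of $X$. By \eqref{eq:lift} and scaling, it satisfies $\sgn(h)Y_{b+1}(h)\ge(3K+1)\psi_{b+1}(h)$ for all $h$ with a positive probability that does not depend on $N$. Add the two inequalities and rescale by $2^{b+1}$. With $q=b+1-a\ge(1-2\eta)N$, we obtain, for large $N$,
\[
\pi\ge cN^{-2}2^{-N(\theta+\eta)}\ge2^{-N(\theta+2\eta)}\ge2^{-q\beta}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:construct}
Let $H>1/2$. The lower limit in \eqref{eq:theta} is a limit. For every $\alpha\in(0,1-\theta)$ there is $c>0$ such that, with positive probability, some compact set $\Lambda\subset[1/4,3/4]$ satisfies $\dim\Lambda\ge\alpha$ and
\begin{equation}\label{eq:strong}
\sgn(h)\big(B(t+h)-B(t)\big)\ge c|h|^H\qquad\text{for all }t\in\Lambda,\ |h|\le1.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:exponent}, $\theta<1$. Choose $\beta\in(\theta,1-\alpha)$ and take $q,K,\pi$ from Lemma~\ref{lem:block}. For $k\ge0$, let $E_k(t)$ be the event that, for all $h$,
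\[
\sgn(h)\sum_{-(k+1)q<l\le-kq}Y_l^t(h)\ge(K+1)\psi_{-kq}(h)-K\psi_{-(k+1)q}(h).
\]
It has probability $\pi$ and is determined by the restriction of $W$ to
\[
R_k(t)=\{(u,r):2^{-(k+1)q}<\max(|u-t|,r)\le2^{-kq}\}.
\]
For $n\ge1$ put $\delta=2^{-nq}$ and
\[
F_n(t)=\bigcap_{k=0}^{n-1}E_k(t)\cap\Big\{\sum_{l>0}2^{-\gamma l}\xi_l(t)\le K\Big\}\cap\Big\{\sum_{l\le-nq}2^{-\gamma|l+nq|}\xi_l(t)\le K\Big\}.
\]
These $n+2$ events are independent. So $\pi_n:=\PP(F_n(t))\ge\pi^n/4$, and $\pi_n$ does not depend on $t$.

\medskip\noindent\textit{The path on $F_n(t)$.}
Let $|h|\le1$. Summing the inequalities that define $E_0(t),\dots,E_{n-1}(t)$ gives the lower bound
\[
K\psi_0(h)+\sum_{k=0}^{n-1}\psi_{-kq}(h)-K\psi_{-nq}(h).
\]
By \eqref{eq:inout}, the scales $l>0$ contribute at most $K|h|=K\psi_0(h)$ in absolute value, and the scales $l\le-nq$ at most $K\delta^H$. Also $\psi_{-nq}\le\delta^H$. If $2^{-(k+1)q}\le|h|\le2^{-kq}$, then $\psi_{-kq}(h)\ge2^{-q}|h|^H$. If $|h|<\delta$, then $|h|^H<\delta^H$. Hence, on $F_n(t)$,
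\begin{equation}\label{eq:approx}
\sgn(h)\big(B(t+h)-B(t)\big)\ge2^{-q}|h|^H-(2K+1)\delta^H,\qquad|h|\le1.
\end{equation}
By scaling, $p\big((2K+1)^{-1/H}2^{nq}\big)\ge\pi_n\ge2^{-nq\beta}/4$. Since $p$ is monotone, the upper limit corresponding to \eqref{eq:theta} is at most $\beta$. Letting $\beta\downarrow\theta$ proves the first claim.

\medskip\noindent\textit{Estimate of the second moment.}
Suppose $2^{-(j+1)q}<|t-s|\le2^{-jq}$ with $j\ge0$. If $k\ge j+2$ and $(u,r)\in R_k(s)$, then
\[
2^{-(j+2)q}<\max(|u-t|,r)\le2^{-(j-1)q}.
\]
So the events $E_k(s)$ with $k\ge j+2$, together with the events $E_k(t)$ with $k\notin\{j-1,j,j+1\}$, are independent. This gives
\[
\PP(F_n(s)\cap F_n(t))\le\pi^{n-3}\pi^{n-j-2}\le C\pi_n^2\,|t-s|^{-\beta}.
\]
For $s=t$ we have $\pi_n\le4\pi_n^2\delta^{-\beta}$. Let $\mu_n$ be the random measure with density
\[
\pi_n^{-1}\sum_{t\in\delta\Z\cap[1/4,3/4)}1_{F_n(t)}1_{[t,t+\delta]},
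\]
and write $\mathscr E(\mu)=\iint|x-y|^{-\alpha}\mu(dx)\mu(dy)$. Then $\EE\mu_n(\R)=1/2$. Since $\alpha+\beta<1$,
\[
\EE\mu_n(\R)^2\le\EE\mathscr E(\mu_n)\le C\int_0^1\!\!\int_0^1|x-y|^{-\alpha-\beta}dx\,dy<\infty,
\]
uniformly in $n$.

\medskip\noindent\textit{Passage to the limit.}
By the Paley--Zygmund and Markov inequalities, there are $c_0,C_0>0$ such that
\[
\PP\big(\mu_n(\R)\ge1/4,\ \mathscr E(\mu_n)\le C_0\big)\ge c_0\qquad\text{for all }n.
\]
With probability at least $c_0$, this event occurs for infinitely many $n$. In that case a subsequence of $(\mu_n)$ converges weakly to a nonzero measure $\mu$ with $\mathscr E(\mu)\le C_0$. By the energy method, $\Lambda=\supp\mu$ has dimension at least $\alpha$. Every point of $\Lambda$ is a limit, along the subsequence, of points $t_n$ for which $F_n(t_n)$ occurs. So \eqref{eq:strong} follows from \eqref{eq:approx} and the continuity of $B$.
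\end{proof}

The last lemma holds for all $H$. It says that a path predicted to stay near a level has a fair chance of spending time there.

\begin{lem}\label{lem:occ}
For every $M>0$ there is $c_1=c_1(M,H)\in(0,1)$ with the following property. Let $a\ge0$, $r>0$, $y\in\R$ and $0<\varepsilon\le r^H$. On the event that $|\EE(B(s)\mid\F_a)-y|\le Mr^H$ for almost every $s\in[a,a+r]$,
\[
\PP\Big(\int_a^{a+r}1_{\{|B(s)-y|\le\varepsilon\}}ds\ge c_1\varepsilon r^{1-H}\ \Big|\ \F_a\Big)\ge c_1.
\]
\end{lem}

\begin{proof}
Let $O$ be the integral taken over $[a+r/2,a+r]$ only. For $s$ in this interval, \eqref{eq:lnd} shows that the conditional density of $B(s)$ is at least $c(M)r^{-H}$ on $[y-\varepsilon,y+\varepsilon]$. Thus $\EE(O\mid\F_a)\ge c(M)\varepsilon r^{1-H}$. For $s<s'$ in the same interval, conditioning first on $\F_s$ and using \eqref{eq:lnd} twice gives
\[
\PP\big(|B(s)-y|\le\varepsilon,\ |B(s')-y|\le\varepsilon\mid\F_a\big)\le C\varepsilon^2r^{-H}(s'-s)^{-H}.
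\]
Hence $\EE(O^2\mid\F_a)\le C\varepsilon^2r^{2-2H}$, and the Paley--Zygmund inequality applies.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We start with Theorem~\ref{thm:level}, which is used in the other proofs.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:level}}]
By stationarity of increments, it suffices to consider points of $B^{-1}(x)\setminus\supp L(x,\cdot)$ in $(0,\infty)$. Fix positive rationals $\rho$ and $a_1<\dots<a_m$ such that the intervals $J_i=[a_i,a_i+2\rho]$ are disjoint. Let
\[
\mathscr X=\big\{x:\ x\in B([a_i,a_i+\rho])\text{ and }L(x,J_i)=0\text{ for all }i\le m\big\}.
\]
The complement of $\supp L(x,\cdot)$ is open, so the levels in question are covered by countably many sets of this form. It is therefore enough to prove the claim for $\mathscr X$.

Take $K$ from Lemma~\ref{lem:scales} with $A=4$, and $c_1$ from Lemma~\ref{lem:occ} with $M=2K+2$. Fix $\lambda\in(0,1/4]$ with $e^\lambda(1-c_1)\le1$, and note that $e^\lambda+e^{-3\lambda}\le2$. With $\kappa$ as in (L2), put
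\[
R=\lceil3/\kappa\rceil,\qquad c_*=\frac{\lambda}{2R\log2}.
\]
All these constants depend only on $H$. For large $n$ let $\varepsilon=2^{-Rn}$ and $S_n=\{-2n,\dots,-n-1\}$.

\medskip\noindent\textit{Step 1. A sequence of trials.}
Fix $y\in\R$. Let $\tau_i$ be the first point of $2^{-4n}\Z\cap[a_i,a_i+\rho]$ with $|B(\tau_i)-y|\le2\cdot2^{-2nH}$. If there is no such point, call the index $i$ \emph{void} and put $\tau_i=a_i+\rho$. Each $\tau_i$ is a stopping time with finitely many values.

For $j\in S_n$ and $r=2^j$, \emph{trial} $(i,j)$ takes place on the interval $[\tau_i+r,\tau_i+2r]\subset J_i$. These $mn$ intervals have disjoint interiors, and their chronological order is the lexicographic order of $(i,j)$. Call the trial
\begin{itemize}
\item \emph{successful} if $B$ spends time at least $c_1\varepsilon r^{1-H}$ in $[y-\varepsilon,y+\varepsilon]$ during the trial;
\item \emph{calm} if $|B(\tau_i+h)-B(\tau_i)|\le2Kr^H$ for all $0\le h\le2r$.
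\end{itemize}
Define the weight $w_{i,j}$ to be $0$ if $i$ is void or the trial is successful. Otherwise let $w_{i,j}=e^\lambda$ if the trial is calm, and $w_{i,j}=e^{-3\lambda}$ if it is not. The weight is determined by the end of the trial.

We claim that $\EE(w_{i,j}\mid\mathscr G)\le1$, where $\mathscr G=\F_{\tau_i+r}$. We may assume that $i$ is not void. If $\PP(\text{calm}\mid\mathscr G)\le1/2$, then
\[
\EE(w_{i,j}\mid\mathscr G)\le\tfrac12(e^\lambda+e^{-3\lambda})\le1.
\]
Otherwise, for each $s$ in the trial interval, the conditional law of $B(s)$ gives mass more than $1/2$ to the interval of radius $2Kr^H$ around $B(\tau_i)$. This law is normal, so its mean lies in that interval, and hence within $(2K+2)r^H$ of $y$. Apply Lemma~\ref{lem:occ} for each of the finitely many values of $\tau_i$. The trial is successful with conditional probability at least $c_1$, so $\EE(w_{i,j}\mid\mathscr G)\le e^\lambda(1-c_1)\le1$.

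This proves the claim, and successive conditioning gives
\begin{equation}\label{eq:weights}
\EE\prod_{i,j}w_{i,j}\le1.
\end{equation}

\medskip\noindent\textit{Step 2. A long run of failures is unlikely.}
Let $\Omega_n$ be the event that, for every $t\in2^{-4n}\Z\cap\bigcup_iJ_i$, fewer than $n/8$ indices $j\in S_n$ satisfy $\Xi_{j+1}(t)>K$. By Lemma~\ref{lem:scales}, $\PP(\Omega_n^c)\le C2^{4n}e^{-4n}$. So a.s.\ $\Omega_n$ occurs for all large $n$.

Let $G_n(y)$ be the event that $\Omega_n$ occurs, no index is void and no trial is successful. On $G_n(y)$, by \eqref{eq:osc}, at least $7mn/8$ trials are calm. Hence $\prod w_{i,j}\ge e^{\lambda mn/2}$ on this event, and \eqref{eq:weights} yields
\[
\PP(G_n(y))\le e^{-\lambda mn/2}=\varepsilon^{c_*m}.
\]
Let $N_n$ be the number of $y\in\varepsilon\Z\cap[-n,n]$ for which $G_n(y)$ occurs. Then $\EE N_n\le3n\,\varepsilon^{c_*m-1}$. By the Borel--Cantelli lemma, a.s.,
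\begin{equation}\label{eq:count}
N_n\le n^3\varepsilon^{c_*m-1}\qquad\text{for all large }n.
\end{equation}

\medskip\noindent\textit{Step 3. Covering $\mathscr X$.}
Let $x\in\mathscr X$, and let $y$ be a point of $\varepsilon\Z$ nearest to $x$. The following statements hold a.s.\ for all large $n$, uniformly in $x\in\mathscr X$.

First, $|y|\le n$. Second, $B$ is H\"older continuous of order $2H/3$, so each interval $[a_i,a_i+\rho]$ contains a point of $2^{-4n}\Z$ at which $|B-x|\le2^{-2nH}$. Hence no index is void. Third, by (L2) and $L(x,J_i)=0$, the time spent in $[y-\varepsilon,y+\varepsilon]$ during $J_i$ is
\[
\int_{y-\varepsilon}^{y+\varepsilon}L(z,J_i)\,dz\le C(\omega)\,\varepsilon^{1+\kappa}\le C(\omega)\,\varepsilon\,2^{-3n}<c_1\varepsilon\,2^{-2n}.
\]
Every trial has $r^{1-H}\ge2^{-2n}$, so none is successful.

Thus $G_n(y)$ occurs, and $\mathscr X$ is covered by $N_n$ intervals of length $\varepsilon$. By \eqref{eq:count}, $\mathscr X$ is empty if $c_*m>1$, and $\dim\mathscr X\le1-c_*m$ otherwise.
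\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:inc}}]
The case $H=1/2$ is the theorem of \cite{DEK61}. Let $H\ne1/2$.

\medskip\noindent\textit{Step 1. Upper bounds.}
Let $\Inc_\rho=\{t:Q_\rho^-(t)=Q_\rho^+(t)=0\}$, so that $\Inc=\bigcup_n\Inc_{1/n}$. By scaling and stationarity of increments, it suffices to treat $\Inc_1\cap[0,1]$. Let $\eta\in(0,1)$, $\delta\le1/2$ and $\varepsilon=\delta^{H(1-\eta)}$.

Suppose that $t\in\Inc_1\cap[0,\delta]$ and that $|B|\le\varepsilon$ on $[0,\delta]$. Then $B\le B(t)\le\varepsilon$ on $[-1/2,0]$, and $B\ge-\varepsilon$ on $[0,1/2]$. By scaling,
\[
\PP(\Inc_1\cap[0,\delta]\ne\emptyset)\le p\big(\delta^{-(1-\eta)}/2\big)+\PP\Big(\sup_{[0,1]}|B|>\delta^{-H\eta}\Big).
\]
The last term decays faster than any power of $\delta$. So, for each $\theta'<\theta$ and $\delta=2^{-n}$, the expected number of intervals $[i\delta,(i+1)\delta]\subset[0,1]$ that meet $\Inc_1$ is $O(\delta^{\theta'-1})$.

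If $H<1/2$, Lemma~\ref{lem:exponent} allows us to take $\theta'>1$, and so $\Inc=\emptyset$ a.s. If $H>1/2$, Markov's inequality and the Borel--Cantelli lemma give $\dim\Inc\le1-\theta$ a.s. H\"older continuity then gives $\dim B(\Inc)\le(1-\theta)/H$.

\medskip\noindent\textit{Step 2. Lower bounds.}
Let $H>1/2$ and $0<\alpha<1-\theta$. For a bounded open interval $I$, let $A_I$ be the event that $\dim(\Inc\cap I)\ge\alpha$ and $\dim B(\Inc\cap I)\ge\alpha/H$.

The set $\Lambda$ of Lemma~\ref{lem:construct} is contained in $\Inc$. By \eqref{eq:strong}, $|B(t)-B(s)|\ge c|t-s|^H$ for $s,t\in\Lambda$, so
\begin{equation}\label{eq:image}
\dim B(\Lambda)\ge\alpha/H.
\end{equation}
Hence $\PP(A_{(0,1)})>0$. The increments of $B$ are mixing under time shifts, since they are Gaussian and their covariances tend to zero. By the ergodic theorem, a.s.\ one of the events $A_{(k,k+1)}$, $k\ge0$, occurs. Therefore $\PP(A_{(0,n)})\to1$.

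By scaling and stationarity of increments, $\PP(A_I)$ does not depend on $I$. So it equals $1$. Taking intervals with rational endpoints and letting $\alpha\uparrow1-\theta$ proves both dimension formulas.

\medskip\noindent\textit{Step 3. The exponent.}
Existence of the limit and the bound $\theta<2-2H$ are contained in Lemmas~\ref{lem:construct} and~\ref{lem:exponent}. By \eqref{eq:strong}, each $t\in\Lambda$ is an isolated point of its level set. By (L1) it lies outside $\supp L(B(t),\cdot)$. Thus $B(\Lambda)\subset\mathscr L_1$. Theorem~\ref{thm:level} and \eqref{eq:image} give $\alpha/H\le1-c_*$ for all $\alpha<1-\theta$. Hence $\theta\ge1-H+c_*H>1-H$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ray}}]
Work on the almost sure event of Theorem~\ref{thm:level}, and let $x\in\mathscr Z(J)$. The interior of $J$ does not meet $\supp L(x,\cdot)$, so it contains only finitely many zeros of $B-x$. This function takes both signs there, so it changes sign at one of these zeros. That zero is a point of increase of $B$ or of $-B$.

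Since $-B$ is also an fBm, Theorem~\ref{thm:inc} proves the claim for $H\le1/2$. For $H>1/2$ it gives $\dim\mathscr Z(J)\le(1-\theta)/H$ a.s.

Conversely, let $H>1/2$ and let $\Lambda$ be as in Lemma~\ref{lem:construct}. If $t\in\Lambda$, then \eqref{eq:strong} shows that $B(0)<B(t)<B(1)$, and that $t$ is the only time in $[0,1]$ at which $B$ takes the value $B(t)$. By (L1), $L(B(t),[0,1])=0$. Thus $B(\Lambda)\subset\mathscr Z([0,1])$. By \eqref{eq:image}, for each $\alpha\in(0,1-\theta)$ we have $\dim\mathscr Z([0,1])\ge\alpha/H$ with positive probability.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor}}]
If $L(x,J)=0$, then $B^{-1}(x)\cap J$ is finite by Theorem~\ref{thm:level}. If $L(x,J)>0$, we repeat the known argument; cf.\ \cite{MP87}. Properties (L1) and (L3) and the mass distribution principle give $\dim(B^{-1}(x)\cap J)\ge1-H$.

For the reverse bound, divide $J$ into intervals of length $\delta$ and fix $\eta\in(0,H)$. Each of these intervals that meets $B^{-1}(x)$ is contained in $\{t\in J:|B(t)-x|\le C(\omega)\delta^{H-\eta}\}$. Since $L(\cdot,J)$ is bounded, this set has Lebesgue measure $O(\delta^{H-\eta})$. So there are $O(\delta^{H-\eta-1})$ such intervals, and the dimension is at most $1-H$. The last assertion follows from Theorem~\ref{thm:ray}.
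\end{proof}

\end{document}
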